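# Menger curvature and Lipschitz images

Claude

*Autonomous unpublished manuscript*

## Introduction

A few definitions come first. The total Menger curvature of a finite Borel measure $\mu$ on $\mathbb C$ is given by

$$c^2(\mu)=\iiint c(x,y,z)^2\,d\mu(x)\,d\mu(y)\,d\mu(z),$$

where $c(x,y,z)$ is the reciprocal of the radius of the circle through $x,y,z$. The measure has linear growth if $\mu(B(x,r))\le Cr$ for all balls. A compact set $E$ is removable if every bounded holomorphic function on $\mathbb C\setminus E$ is constant. We write $|A|$ for Lebesgue measure, and $\mathrm{Fav}(E)$ for the mean length of the orthogonal projections of $E$. Our main result is the following.

**Theorem 0.1.** *There are a compact set $E\subset\mathbb C$ and a probability measure $\mu$ on $E$, with linear growth and $c^2(\mu)<\infty$, such that*

$$|f(E)|=0\quad\text{for every Lipschitz function } f:E\to\mathbb R .$$

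*One can also arrange that $\mu(B(x,r))/r\to0$ at every point and that $\mathcal H^h(E)=0$, where $h$ is any prescribed increasing function with $h(r)/r\to0$ as $r\to0$.*

Two lines of earlier work come closest. Jones and Murai [7] found a nonremovable set with $\mathrm{Fav}(E)=0$, and Joyce and Mörters [8] found a set of finite curvature whose orthogonal projections are all null. These results concern linear maps only. Vitushkin, Ivanov and Melnikov [20] found a planar set of positive length whose Lipschitz images in $\mathbb R$ are all null (see also [9]). But a set with this property is purely unrectifiable, so it is removable as soon as its length is finite [4]. Theorem 0.1 has the strong feature of each example.

The problem behind it comes from Vitushkin's conjecture [19] that $E$ is removable exactly when $\mathrm{Fav}(E)=0$. This is true for sets of finite length. David's proof [4] ends with the theorem of David and Léger [11] that such a set is rectifiable if its curvature is finite. Mattila [12] disproved the general conjecture by showing that the condition $\mathrm{Fav}(E)=0$, unlike removability, is not conformally invariant. Tolsa [18] later proved that removability is even bilipschitz invariant. There is thus a natural repair of the conjecture, to which Mattila's objection does not apply:

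> **(V)** $E$ is nonremovable if and only if $\mathrm{Fav}(\Phi(E))>0$ for some bilipschitz map $\Phi$ of the plane.

This statement holds for sets of finite length, and I have not found it decided in the literature. It fails, even if $\Phi$ may be any Lipschitz map and a single projection is accepted.

**Theorem 0.2.** *There is a compact set $E\subset\mathbb C$ with the following properties.*

(i) *$E$ is not removable. There is even a nonconstant bounded continuous function on $\mathbb C$ which is holomorphic off $E$.*

(ii) *For every Lipschitz map $\Phi:E\to\mathbb C$, every orthogonal projection of $\Phi(E)$ has length zero.*

*In particular, (V) is false.*

So nonremovability does not force any projection to have positive length, whether linear or not. The "if" part of (V) is, by [18], equivalent to the half of Vitushkin's conjecture which is still open (see [2], [3]). The present paper does not decide that half.

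There is little room for such an example. By [10], it must have Hausdorff dimension 1. By [11], it cannot have $\sigma$-finite length. The last assertion of Theorem 0.1 shows that no weaker gauge condition can replace $\sigma$-finiteness here.

The construction works in every dimension. For a measure $\mu$ on $\mathbb R^{n+1}$, put

$$\Theta(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \beta(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\mathrm{dist}(y,L)}{r}\Big)^2d\mu(y),$$

where $L$ ranges over hyperplanes.

**Theorem 0.3.** *For every $n\ge1$ there are a compact set $E\subset\mathbb R^{n+1}$ and a probability measure $\mu$ on $E$ such that*

(i) *$\Theta$ is bounded, and $\displaystyle\sup_{x\in E}\int_0^\infty\beta(x,r)^2\,\Theta(x,r)^p\,\frac{dr}r<\infty$ for every $p>0$;*

(ii) *the $n$-dimensional Riesz transform is bounded on $L^2(\mu)$, and $E$ is not removable for Lipschitz harmonic functions;*

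(iii) *$|f(E)|=0$ for every Lipschitz map $f:E\to\mathbb R^n$.*

The proof has parallels with two ideas by which Léger [11] dispenses with Ahlfors regularity. The first is that curvature and flatness must be compared with the density taken into account. Our comparison runs in the opposite direction: a non-flat scale of density $\theta$ costs only $\theta^2$ in curvature. The second is his bound for the low density set, which rests on the length a curve must spend in crossing the balls strung along it. Something similar happens to the image of a segment under $f$. That image has to cross what has already been covered, and the length it spends there is lost. The resulting loss is of order $\theta$.

Some ingredients are borrowed. The use of widely separated scales against an arbitrary Lipschitz map goes back to [20]. Densities with $\sum\theta_j=\infty$ and $\sum\theta_j^2<\infty$ are familiar from [13] and [8]. The recursion of Section 4 is that of a branching process, and such processes are used for random Cantor sets in [16]; see [1] for non-homogeneous random sets. Here the same recursion controls all Lipschitz maps at once on a deterministic set.

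## 1. First reduction

The three theorems follow from two propositions about one family of sets, which we now describe.

We work in $\mathbb R^{n+1}$. The height of a point is its last coordinate, and $e$ is the last basis vector. Balls are closed, $A(t)$ is the closed $t$-neighbourhood of $A$, and $C$ depends only on $n$. A *plate* is a closed $n$-dimensional cube in a horizontal hyperplane, with edges parallel to the axes. Its side is $\ell(S)$ and its measure is $|S|=\ell(S)^n$.

Fix positive numbers $\delta_j$ and $\theta_j$, $j\ge0$, with

$$\theta_0=1,\qquad 1\le\frac{\theta_j}{\theta_{j+1}}\le\frac32,$$

and set

$$\rho_j=\frac{\theta_j}{2\theta_{j+1}}\in\Big[\frac12,\frac34\Big],\qquad c_0=1-\Big(\frac34\Big)^{1/n}.$$

A plate $S$ of generation $j$ is *split* as follows.

- Choose $0<d(S)\le\min(\ell(S)/4,\delta_j)$. The *lower layer* is $S$ and the *upper layer* is $S+d(S)e$.
- Cut each layer into congruent cubes, called *cells*, of side at most $d(S)/4$. The two layers may use different sides.
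- In each cell, take the concentric plate whose measure is $\rho_j$ times that of the cell. These plates are the *children* of $S$, and have generation $j+1$.

A *scheme* starts from a unit plate, of generation 0, and splits every plate that appears. The *box* of $S$ is $\widehat S=S+[0,2d(S)]e$.

If $S'$ is a child of $S$ lying in a cell of side $s$, then

$$\frac s2\le\ell(S')\le(1-c_0)s,\qquad 2d(S')\le\frac{\ell(S')}2\le\frac{d(S)}8. \tag{1.1}$$

Hence the boxes of the children lie in $\widehat S$. Two of them are at least $c_0s$ apart if they come from the same layer, with cells of side $s$. They are at least $d(S)/2$ apart if they come from different layers.

The children of $S$ have total measure $2\rho_j|S|=\theta_j|S|/\theta_{j+1}$. So the plates of generation $j$ have total measure $1/\theta_j$. It follows that the compact set

$$E=\bigcap_{j\ge0}\ \bigcup_{S\text{ of generation }j}\widehat S$$

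carries a unique probability measure $\mu$ such that $\mu(\widehat S)=\theta_j|S|$ for every plate $S$ of generation $j$.

**Proposition 1.1.** *For every scheme, $\Theta\le C$, and $\Theta(x,r)\to0$ as $r\to0$ at every point if $\theta_j\to0$. For $x\in E$ and $p\ge0$,*

$$\int_0^\infty\beta(x,r)^2\,\Theta(x,r)^p\,\frac{dr}r\le C^{1+p}\sum_j\theta_j^{1+p}.$$

*If $n=1$, then $c^2(\mu)\le C\sum_j\theta_j^2$.*

**Proposition 1.2.** *If $\sum_j\theta_j=\infty$, there is a scheme such that $|f(E)|=0$ for every Lipschitz map $f:E\to\mathbb R^n$.*

We also need three published results.

(a) A compact subset of $\mathbb C$ carrying a nonzero measure with linear growth and finite curvature is not removable [15]. If, in addition, $\mu(B(x,r))/r\to0$ at every point, some nonconstant bounded continuous function on $\mathbb C$ is holomorphic off the set [17].

(b) Let $\mu$ be a finite measure with $\Theta$ bounded, and suppose that for some constant $M$ and all balls $B$,
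$$\int_B\int_0^{r(B)}\beta(x,r)^2\,\Theta(x,r)\,\frac{dr}r\,d\mu(x)\le M\mu(B).$$
Let $K$ be an odd kernel, $C^2$ away from 0, with $|\nabla^iK(x)|\le M|x|^{-n-i}$ for $i=0,1,2$. Then the truncated singular integrals with kernel $K$ are uniformly bounded on $L^2(\mu)$ [6].

(c) A compact subset of $\mathbb R^{n+1}$ is not removable for Lipschitz harmonic functions if it carries a nonzero measure for which $\Theta$ is bounded and the $n$-dimensional Riesz transform is bounded on $L^2(\mu)$ [21].

*Proof of Theorems 0.1, 0.2 and 0.3.* Take $\theta_j=2/(j+2)$ and the scheme given by Proposition 1.2. Since $\sum\theta_j^{1+p}<\infty$ for $p>0$, Proposition 1.1 gives Theorem 0.3 (i). Then (b) and (c) give (ii), and (iii) is Proposition 1.2.

For $n=1$, the two propositions give Theorem 0.1, apart from the assertion about $h$. For that assertion, choose $\delta_j$ so small that $h(r)\le\theta_{j+1}r/(j+1)$ whenever $r\le2\delta_j$. The box of a plate $S$ of generation $j+1$ has diameter at most $2\ell(S)\le2\delta_j$. Summing over this generation,

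$$\sum_S h(\operatorname{diam}\widehat S)\le\frac{2\theta_{j+1}}{j+1}\sum_S\ell(S)=\frac2{j+1}.$$

Hence $\mathcal H^h(E)=0$.

Theorem 0.2 follows from Theorem 0.1 and (a), because the composition of $\Phi$ with an orthogonal projection is a Lipschitz function. □

## 2. The $\beta$ functions and the curvature of $\mu$

This section proves Proposition 1.1. Fix a scheme and a point $x\in E$. Let $S_0,S_1,\dots$ be the plates whose boxes contain $x$, and write

$$\ell_j=\ell(S_j),\qquad d_j=d(S_j),\qquad I_j=I_j(x)=[c_0\ell_{j+1},\,c_0\ell_j).$$

We have $\ell_{j+1}\le\ell_j/16$, so the intervals $I_j$ partition $(0,c_0)$. For $r\in I_j$, put

$$w(r)=\ell_{j+1}\ \text{ if } r<d_j/2,\qquad w(r)=2d_j\ \text{ otherwise}.$$

**Lemma 2.1.** *If $r\in I_j$, then $\mu(B(x,r))\le C\theta_jr^n$, and the height of every point of $E\cap B(x,r)$ differs from that of $x$ by at most $w(r)$.*

*Proof.* We first check that

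$$\mathrm{dist}(\widehat S_j,\,E\setminus\widehat S_j)\ge c_0\ell_j.$$

This is vacuous for $j=0$. It passes from $j$ to $j+1$ because the boxes of the other children of $S_j$ are at distance at least $c_0\ell_{j+1}$ from $\widehat S_{j+1}$.

Thus $E\cap B(x,r)\subset\widehat S_j$, a box of thickness $2d_j$. If $r<d_j/2$, the ball meets only boxes coming from the layer of $S_{j+1}$. All children in this layer have side $\ell_{j+1}$, so by (1.1) their boxes lie in a horizontal slab of thickness $\ell_{j+1}/2$. This proves the statement about heights.

Consider a layer of $S_j$ whose cells have side $s$. Each of its children has a box of mass $\theta_js^n/2$, and the ball meets at most $(2r/s+2)^n$ of these boxes. So the layer contributes at most $\theta_j(2r+2s)^n$ to $\mu(B(x,r))$. For the layer of $S_{j+1}$ we have $s\le2\ell_{j+1}\le2r/c_0$. The other layer contributes only if $r\ge d_j/2$, and then $s\le r$. □

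For $r\ge c_0$ we have $\mu(B(x,r))\le1\le Cr^n$. A ball which meets $E$ lies in a ball of twice the radius centred on $E$. The two assertions about $\Theta$ follow.

To estimate $\beta$, use the horizontal hyperplane through $x$. For $r\in I_j$, the lemma gives $\beta(x,r)^2\le C\theta_j(w(r)/r)^2$. Moreover,

$$\int_{I_j}\Big(\frac{w(r)}r\Big)^2\frac{dr}r\le\int_{c_0\ell_{j+1}}^\infty\ell_{j+1}^2\frac{dr}{r^3}+\int_{d_j/2}^\infty4d_j^2\frac{dr}{r^3}\le C.$$

For $r\ge c_0$ we have $\beta(x,r)^2\le Cr^{-2}$. Summing over $j$ proves the bound on the $\beta$ integral.

For $y\ne x$, let $\sigma(x,y)$ be the absolute difference of the heights of $x$ and $y$, divided by $|x-y|$. If $y\in E$ and $|x-y|\in I_j$, then $\sigma(x,y)\le w(|x-y|)/|x-y|$. Treat the ranges $|x-y|<d_j/2$ and $|x-y|\ge d_j/2$ separately, and cut each into dyadic annuli. Lemma 2.1 then gives

$$\int_{|x-y|\in I_j}\frac{\sigma(x,y)^2}{|x-y|^n}\,d\mu(y)\le C\theta_j. \tag{2.1}$$

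Now let $n=1$.

**Lemma 2.2.** *If $t\in I_j$, then*

$$\int_{|z-x|\ge t}\frac{d\mu(z)}{|z-x|^2}\le\frac{C\theta_j}t .$$

*Proof.* We claim that $\Theta(x,r)\le C\theta_j(r/t)^{1/2}$ for all $r\ge t$. This is Lemma 2.1 if $r\in I_j$. If $r\in I_i$ with $i<j$, then $r/t\ge\ell_{i+1}/\ell_j\ge16^{j-i-1}$, so

$$\theta_i\le(3/2)^{j-i}\theta_j\le2\theta_j(r/t)^{1/2}.$$

If $r\ge c_0$, then $r/t\ge16^j$ and $1\le(3/2)^j\theta_j$. This proves the claim. The integral in the statement is at most $2\int_t^\infty\Theta(x,r)\,r^{-2}dr$, and the lemma follows. □

Take three distinct points $x,y,z$. By the law of sines, $c(x,y,z)$ is twice the sine of the angle at $y$, divided by $|x-z|$. This sine is at most $\sigma(x,y)+\sigma(y,z)$. Therefore

$$c(x,y,z)^2\le\frac{8\big(\sigma(x,y)^2+\sigma(y,z)^2\big)}{|x-z|^2}.$$

At the cost of a factor 3, we may integrate only over the triples whose longest side is $|x-z|$. Using also the symmetry between $x$ and $z$, we get

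$$c^2(\mu)\le48\iint\sigma(x,y)^2\Big(\int_{|z-x|\ge|x-y|}\frac{d\mu(z)}{|z-x|^2}\Big)d\mu(y)\,d\mu(x).$$

Fix $x$. By Lemma 2.2 and (2.1), the points $y$ with $|x-y|\in I_j(x)$ contribute at most $C\theta_j^2$. The points with $|x-y|\ge c_0$ contribute at most $C=C\theta_0^2$. Proposition 1.1 is proved. □

## 3. The boundary of a Lipschitz image

From now on, a *contraction* is a 1-Lipschitz map $f:\mathbb R^{n+1}\to\mathbb R^n$. Every Lipschitz map $E\to\mathbb R^n$ extends to a constant multiple of a contraction, so it suffices to prove Proposition 1.2 for contractions. A contraction does not increase the measure of a compact subset of a plate.

We have to choose our scales before $f$ is known. The next lemma provides the uniformity needed for this. It is evident for $n=1$, since the image of a plate is then an interval.

**Lemma 3.1.** *Let $A$ be a finite union of plates and let $\varepsilon>0$. There is $t>0$ such that, for every contraction $f$,*

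$$|f(A)(t)\setminus f(A)|\le\varepsilon,\qquad \big|\{y\in f(A):B(y,t)\not\subset f(A)\}\big|\le\varepsilon.$$

*Proof.* Both sets lie in the $t$-neighbourhood of $\partial f(A)$. The boundary of a finite union lies in the union of the boundaries. So it is enough to show, for a single plate $S$, that $|(\partial f(S))(t)|\to0$ as $t\to0$, uniformly in $f$. We identify $S$ with a cube of $\mathbb R^n$.

Suppose this fails. Then there are contractions $f_k$ and numbers $t_k\to0$ such that the sets $U_k=(\partial f_k(S))(t_k)$ have measure bounded below. After translating the images and passing to a subsequence, we may assume that $f_k$ converges uniformly on $S$ to a 1-Lipschitz map $f$.

Let $Z$ be the image under $f$ of the boundary of $S$, together with the images of the interior points where $Df$ does not exist or is singular. By Rademacher's theorem and the area formula, $|Z|=0$. We show that a point $y\notin Z$ belongs to only finitely many $U_k$.

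If $y\notin f(S)$, then $\mathrm{dist}(y,f_k(S))$ is bounded below for large $k$, and the assertion is clear.

Otherwise $y=f(x)$, where $x$ is an interior point and $L=Df(x)$ is invertible. For some $r>0$ and all large $k$,

$$|L^{-1}(f_k(x+u)-y)-u|\le r/2\qquad\text{whenever }|u|\le r.$$

If $|v|\le r/2$, the map $u\mapsto u+v-L^{-1}(f_k(x+u)-y)$ sends $B(0,r)$ into itself. By Brouwer's theorem it has a fixed point, which satisfies $f_k(x+u)=y+Lv$. Thus $f_k(S)$ contains the fixed neighbourhood $y+L(B(0,r/2))$ of $y$ for all large $k$. Again $y\notin U_k$ for large $k$.

The sets $U_k$ lie in a fixed ball, so $|U_k|\to0$ by dominated convergence. This is a contradiction. □

## 4. Construction of the scheme

### 4.1. Finitely many generations

For $0\le j\le N$, define numbers $p_{j,N}\in(0,1]$ by

$$p_{N,N}=1,\qquad 1-p_{j,N}=(1-\rho_j\,p_{j+1,N})^2 .$$

These are the survival probabilities in a binary tree whose edges from level $j$ to level $j+1$ are kept independently with probability $\rho_j$. We show that the scales can be chosen so that no contraction does appreciably better than this random model. The order of the choices is essential: all the generations in the upper layer are built before the cells of the lower layer are chosen.

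**Lemma 4.1.** *Let $S$ be a plate of generation $j\le N$, and let $\varepsilon,\eta>0$. One can split $S$ and its descendants down to generation $N$, with $d(S)\le\eta$ if $j<N$, so that the union $A$ of the resulting plates of generation $N$ satisfies*

$$|f(A)|\le(p_{j,N}+\varepsilon)|S|\qquad\text{for every contraction } f.$$

*Proof.* We argue by downward induction on $j$. If $j=N$, then $A=S$ and $|f(S)|\le|S|$.

Let $j<N$. Fix $0<\tau\le1/3$ and put $q=\rho_j(p_{j+1,N}+\tau)$, so that $q\le1$.

*The distance between the layers.* By Lemma 3.1 we can choose $d=d(S)\le\min(\eta,\delta_j,\ell(S)/4)$ so that

$$|f(S)(2d)\setminus f(S)|\le\tau|S|\qquad\text{for every contraction }f. \tag{4.1}$$

*The upper layer.* Cut it into cells of side at most $d/4$. Apply the induction hypothesis, with $\tau$ in place of $\varepsilon$, to each child. Let $A^+$ be the union of all the plates of generation $N$ obtained in this way. For a contraction $f$, write $J=f(A^+)$. The children in this layer have total measure $\rho_j|S|$, so

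$$|J|\le q|S|. \tag{4.2}$$

Since $A^+\subset\widehat S\subset S(2d)$, we have $J\subset f(S)(2d)$. Hence $|J\setminus f(S)|\le\tau|S|$ by (4.1).

The set $A^+$ is now a fixed finite union of plates. By Lemma 3.1 there is $t>0$, independent of $f$, such that

$$J^\circ=\{y:B(y,t)\subset J\}$$

satisfies $|J\setminus J^\circ|\le\tau|S|$. Therefore

$$|J^\circ\cap f(S)|\ge|J|-2\tau|S|. \tag{4.3}$$

*The lower layer.* Cut $S$ into cells of side $s\le\min\big(d/4,\ t/(\sqrt n+1)\big)$. Apply the induction hypothesis, again with $\tau$, to each child. For a cell $R$, let $A_R$ be the union of the plates of generation $N$ which come from its child. Then

$$|f(A_R)|\le q|R|. \tag{4.4}$$

By (1.1), every point of $A_R$ is within $(\sqrt n+1)s\le t$ of every point of $R$. This completes the construction, and $A=A^+\cup\bigcup_RA_R$.

*The estimate.* Fix a contraction $f$. Call a lower cell $R$ *lost* if $f(R)$ meets $J^\circ$. In that case $f(A_R)\subset J$, so the cell adds nothing to the image.

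The lower cells fill the whole of $S$. Hence the image of the union of the lost cells contains $J^\circ\cap f(S)$. Since $f$ does not increase measure, (4.3) gives

$$\sum_{R\text{ lost}}|R|\ge|J|-2\tau|S|.$$

Using (4.4) for the other cells, and then (4.2), we obtain

$$\begin{aligned}|f(A)|&\le|J|+q\big(|S|-|J|+2\tau|S|\big)\\&\le(1-q)|J|+(q+2\tau)|S|\\&\le(2q-q^2+2\tau)|S|.\end{aligned}$$

As $\tau\to0$, the last factor tends to $p_{j,N}$. It is enough to take $\tau$ small at the start. □

### 4.2. The size of $p_{j,N}$

**Lemma 4.2.** *For $j<N$,*

$$\frac{p_{j,N}}{\theta_j}\le\frac4{\theta_j+\dots+\theta_{N-1}}.$$

*Proof.* Write $p_i=p_{i,N}$. Since $2\rho_i=\theta_i/\theta_{i+1}$, the recursion reads

$$p_i=\frac{\theta_i}{\theta_{i+1}}\,p_{i+1}\Big(1-\frac{\rho_ip_{i+1}}2\Big).$$

Using $(1-u)^{-1}\ge1+u$, we get

$$\frac{\theta_i}{p_i}\ge\frac{\theta_{i+1}}{p_{i+1}}+\frac{\rho_i\theta_{i+1}}2=\frac{\theta_{i+1}}{p_{i+1}}+\frac{\theta_i}4.$$

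Sum over $j\le i<N$. □

### 4.3. Passage to the limit

*Proof of Proposition 1.2.* We construct integers $0=N_1<N_2<\cdots$ and define the scheme in stages. The union $A_k$ of the plates of generation $N_k$ will satisfy

$$|f(A_k)|\le2/k\qquad\text{for every contraction }f. \tag{4.5}$$

For $k=1$, the set $A_1$ is the unit plate and (4.5) holds.

Suppose that $A_k$ has been constructed and that its plates are not yet split. By Lemma 3.1, choose $\eta_k>0$ such that

$$|f(A_k)(2\eta_k)\setminus f(A_k)|\le1/k\qquad\text{for every contraction }f. \tag{4.6}$$

Since $\sum\theta_j=\infty$, we can choose $N_{k+1}$ with

$$\theta_{N_k}+\dots+\theta_{N_{k+1}-1}\ge4(k+1).$$

Apply Lemma 4.1 to each plate of generation $N_k$, with $N=N_{k+1}$, $\eta=\eta_k$ and $\varepsilon=\theta_{N_k}/(k+1)$. These plates have total measure $1/\theta_{N_k}$. So Lemma 4.2 gives

$$|f(A_{k+1})|\le\frac{p_{N_k,N_{k+1}}+\varepsilon}{\theta_{N_k}}\le\frac2{k+1},$$

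which is (4.5) for $k+1$.

Let $E$ be the limit set of this scheme. Each plate of generation $N_k$ was split with $d(S)\le\eta_k$, so $E\subset A_k(2\eta_k)$. By (4.5) and (4.6), every contraction satisfies $|f(E)|\le3/k$ for all $k$. □

*Remark 4.3.* The condition $\sum\theta_j=\infty$ in Proposition 1.2 is also necessary. For $v\in\mathbb R^n$ with $|v|\le1$, set $\pi_v(x',x_{n+1})=x'-x_{n+1}v$. If $|\pi_v(x-y)|\le t$ and $|x-y|>2t$, then $\sigma(x,y)\ge1/4$. The set of $v$ for which this happens has measure at most $C(t/|x-y|)^n$. For any scheme and any $x\in E$, it follows from Proposition 1.1 and (2.1) that

$$t^{-n}\int_{|v|\le1}\mu\{y:|\pi_v(x-y)|\le t\}\,dv\le C\sum_j\theta_j .$$

If the sum is finite, Fatou's lemma and [14, Theorem 2.12] show that the image of $\mu$ under almost every $\pi_v$ is absolutely continuous. Thus $|\pi_v(E)|>0$.

## 5. A normal operator

We close with a consequence for trace class perturbations. Absolutely continuous spectrum prevents a self-adjoint operator from being diagonal modulo the trace class. For normal operators there is an obstruction which cannot be detected in this way by any Lipschitz function of the operator. The trace argument below is in the spirit of [5].

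**Corollary 5.1.** *There is a bounded normal operator $Z$ such that the spectrum of $f(Z)$ is Lebesgue null for every real Lipschitz function $f$, while $Z$ is not the sum of a diagonal operator and a trace class operator.*

*Proof.* Take $E$ and $\mu$ from Theorem 0.3 with $n=1$, and let $Z$ be multiplication by $z$ on $L^2(\mu)$. The spectrum of $f(Z)$ is contained in the null set $f(E)$.

By (b), the operators

$$T_\varepsilon g(x)=\int_{|x-y|>\varepsilon}\frac{g(y)}{x-y}\,d\mu(y)$$

are uniformly bounded. Let $T$ be a weak limit of them along a sequence $\varepsilon\to0$. The commutator $[Z,T_\varepsilon]$ has kernel $\mathbf 1_{\{|x-y|>\varepsilon\}}$, and $\mu$ has no atoms. So $[Z,T]$ is the orthogonal projection onto the constants, which has trace 1.

Suppose that $Z=D+K$, with $D$ diagonal in some orthonormal basis and $K$ of trace class. Then $[K,T]$ has trace 0, so $[D,T]$ is of trace class and has trace 1. But all the diagonal entries of $[D,T]$ in that basis vanish, which is a contradiction. □
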